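\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\def\ve{\varepsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\D{\mathcal D}
\def\PP{\mathcal P}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}
\setcounter{section}{-1}
\title{Decoupling, affine lattices and lattice points\\ in three-dimensional convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a sharp decoupling inequality for a cubic surface in $\R^7$ and deduce a fourteenth moment estimate for the points of a random affine lattice near a paraboloid. This yields a three-dimensional form of the Bombieri--Iwaniec method. It gives the remainder $O(T^{7/5+\ve})$ in the lattice point problem for every smooth convex body of positive curvature in $\R^3$, improving Guo's exponent $231/158$.
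\end{abstract}

\section{Introduction}

Our main result is an estimate for the lattice point discrepancy
\[
\Delta(T)=\#\big(T\Omega\cap(\Z^3+x_0)\big)-|\Omega|\,T^3. \tag{0.1}
\]
Here $\Omega\subset\R^3$ is a convex body with the origin in its interior, whose boundary is $C^\infty$ and has positive Gaussian curvature. We show that $\Delta(T)\ll T^{7/5+\ve}$. The proof rests on a mean value theorem over the space of affine lattices (Theorem 2), which in turn comes from a decoupling inequality (Theorem 1).

The argument is modelled on the method of Bombieri and Iwaniec \cite{BI}, adapted to planar lattice point problems by Iwaniec and Mozzochi \cite{IM} and by Huxley \cite{Hu}. As remarked in \cite{G}, that method has seemed confined to the plane, and the work in higher dimensions has relied on van der Corput's processes. In three dimensions we proceed as follows.

One has to count lattice points, with an oscillating weight, in a shell of thickness $1/M$ about $T\partial\Omega$. We cut the shell into patches on which the surface is well approximated by a paraboloid. An affine map carries this paraboloid to a standard one, and it carries $\Z^3+x_0$ to an affine lattice $\Lambda_i$ depending on the patch. Two things are then needed:
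\[
\text{a high moment of the count near the standard paraboloid, over all affine lattices,} \tag{0.2}
\]
\[
\text{a bound for the near coincidences among the } \Lambda_i. \tag{0.3}
\]
These are our first and second spacing problems. The patches will be so large that (0.3) is elementary.

The treatment of a first spacing problem by decoupling is due to Bourgain \cite{B}, who used the transversality of osculating spaces at separated points to reduce it to the lower-dimensional decoupling of \cite{BD}. We use this principle in the form given to it by Guo, Li, Yung and Zorin-Kranich \cite{GLYZ}, after Wooley \cite{W}. The weights in Theorem 2 are a version of the refined decoupling of Guth, Iosevich, Ou and Wang \cite{GIOW}.

Theorem 2 is put in the form of a large sieve inequality in Corollary 3. In \S3 we apply it to thin shells and obtain Theorem 4. In \S4 we deduce the bound for (0.1).

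\medskip\noindent
{\bf Theorem 5.} {\sl For every $\ve>0$, uniformly in $x_0\in\R^3$ and $T\ge1$,}
\[
\Delta(T)\ll_{\Omega,\ve}T^{\frac75+\ve}. \tag{0.4}
\]

The classical exponent is $\frac32$, due to Hlawka \cite{Hl}. It was lowered by Kr\"atzel and Nowak \cite{KN}, and then by M\"uller \cite{M} and Guo \cite{G} to
\[
\frac{63}{43}=1.4651\ldots\quad\text{and}\quad\frac{231}{158}=1.4620\ldots
\]
respectively. Thus (0.4) raises the saving over $\frac32$ from $\frac3{79}$ to $\frac1{10}$. Smaller exponents are known for special bodies, such as the ball \cite{HB}, \cite{BK} and certain bodies of revolution \cite{Ch}. The conjectured bound $T^{1+\ve}$ remains open.

In \S5 we record the case of flat tori and comment on the exponent.

We write $e(u)=e^{2\pi iu}$ and $\la y\ra=1+|y|$. The spectrum of a function is the support of its Fourier transform. The number $\ve>0$ is arbitrarily small and may change from line to line.

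\section{A decoupling inequality for a cubic surface}

For $z\in\R^2$ let
\[
\Phi(z)=\big(z_1,\,z_2,\,z_1^2,\,z_1z_2,\,z_2^2,\,z_1|z|^2,\,z_2|z|^2\big)\in\R^7,
\]
and let $\PP$ be the $8$-dimensional space spanned by $1$ and the components of $\Phi$. This space is invariant under translations, dilations and rotations of $z$.

\begin{theorem}
Let $\{\tau\}$ be the partition of $[0,1]^2$ into dyadic squares of side $\delta$. Let $f_\tau$ be Schwartz functions on $\R^7$ with spectrum in the $O(\delta^3)$-neighborhood of $\Phi(\tau)$. Then
\[
\Big\|\sum_\tau f_\tau\Big\|_{14}^{14}\ll\delta^{-2-\ve}\Big(\sum_\tau\|f_\tau\|_{14}^{7/3}\Big)^6. \tag{1.1}
\]
\end{theorem}

The space $\PP$ enters because a small affine motion of the standard paraboloid changes its height over $z$, to first order, by an element of $\PP$. The small exponent $7/3$ will allow us to exploit the sparseness of the lattice points in a thin shell.

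\medskip\noindent
{\bf Remarks.}

(i) Random signs show that the power $\delta^{-2}$ in (1.1) cannot be lowered.

(ii) The only decoupling theorem that we quote is the following. If $g_\tau$ has spectrum in the $\delta^2$-neighborhood of $\{(u_1,u_2,u_1^2,u_1u_2,u_2^2):u\in\tau\}\subset\R^5$, then
\[
\Big\|\sum_\tau g_\tau\Big\|_8\ll\delta^{-\frac14-\ve}\Big(\sum_\tau\|g_\tau\|_8^{8/3}\Big)^{3/8}. \tag{1.2}
\]
This is \cite[Theorem 1.1]{GOZZ} with $p=8$, $q=8/3$. In the notation used there, the exponent is the maximum of $\frac12d'-\frac38\mathfrak d_{d',n'}-\frac14(3-n')$. Here $\mathfrak d_{2,3}=\mathfrak d_{2,2}=2$, $\mathfrak d_{2,1}=\mathfrak d_{1,3}=1$, and the other $\mathfrak d_{d',n'}$ vanish. Enlarging the squares and the neighborhoods by a factor $K$ costs at most $K^{O(1)}$ in (1.2).

\medskip
We need two preliminary observations.

First, regard $\xi\in\R^7$ as the linear functional on $\PP$ with $\xi(1)=1$ and $\xi(\Phi_j)=\xi_j$. For a square $J$ put
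\[
U_J=\{\xi:\ |\xi(p)|\le C_0\sup_J|p|\ \text{ for all }p\in\PP\}.
\]
If $C_0$ is large, $U_\tau$ contains the neighborhood in Theorem 1. The sets $U_J$ increase with $J$. A translation or dilation of $z$ induces an affine map of $\R^7$ that takes $U_J$ to the set attached to the image of $J$. If $J\subset[0,1]^2$ has side $r$ and center $z_J$, and $p$ has bounded coefficients, then Taylor's formula gives, for $\xi\in U_J$,
\[
\xi(p)=p(z^*)+O(r^2),\qquad z^*=(\xi_1,\xi_2)=z_J+O(r). \tag{1.3}
\]

Secondly, any two distinct points are transversal. Let $\PP(z_0)$ consist of the $p\in\PP$ with $p(z_0)=0$ and $\nabla p(z_0)=0$. With $w=z-z_0$, it is spanned by
\[
w_1^2,\quad w_2^2,\quad w_1|w|^2,\quad w_1w_2,\quad w_2|w|^2.
\]
Taking the scalar product with $w-w'$ shows that
\[
\big|w|w|^2-w'|w'|^2\big|\ge\tfrac12\big(|w|^2+|w'|^2\big)|w-w'|. \tag{1.4}
\]
Also, the map $p\mapsto(\nabla p(z),\nabla^2p(z))$ from $\PP(z_0)$ to $\R^5$ has determinant of size $|w|^4$. To see this, rotate so that $w=(t,0)$. The matrix then splits into two blocks, given by $(\partial_1,\partial_1^2,\partial_2^2)$ on the first three polynomials and $(\partial_2,\partial_1\partial_2)$ on the last two. Their determinants are $-12t^2$ and $t^2$. Hence for $\rho\le|z-z_0|\ll1$ there is $q=(q_1,\dots,q_5)\in\PP(z_0)^5$, with coefficients $\ll\rho^{-O(1)}$, such that
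\[
q(z+u)-q(z)=(u_1,u_2,u_1^2,u_1u_2,u_2^2)+O\big(\rho^{-O(1)}|u|^3\big). \tag{1.5}
\]

\medskip\noindent
{\bf Proof of Theorem 1.}
Let $\lambda$ be the infimum of the nonnegative exponents for which
\[
\int\Big|\sum_{\tau\in\mathcal T}f_\tau\Big|^{14}\ll\delta^{-2-\lambda}|\mathcal T|^6 \tag{1.6}
\]
holds for every family $\mathcal T$ of $\delta$-squares and all $f_\tau$ with spectrum in $U_\tau$ and $\|f_\tau\|_{14}\le1$. By the triangle inequality $\lambda$ is finite.

It suffices to show that $\lambda=0$. Indeed, normalize $\sum\|f_\tau\|_{14}^{7/3}=1$ in (1.1). The terms of norm at most $\delta^2$ are harmless. There are $O(t^{-7/3})$ terms of norm $\asymp t$, and we apply (1.6) to each of the $O(\log1/\delta)$ dyadic classes.

Suppose that $\lambda>0$. Fix a large integer $N$, let $\rho$ be the least power of $\frac14$ with $\rho^{3^N}\ge\delta$, and put $\rho_k=\rho^{3^k}$. We write $\lesssim$ for an inequality valid up to a factor $O_{N,\ve}(\rho^{-C}\delta^{-\ve})$ with $C$ absolute.

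Classify the dyadic $\rho_k$-squares by the number of members of $\mathcal T$ that they contain, successively for $k=N,N-1,\dots,0$. At the cost of a power of $\log1/\delta$, we may then assume that each $\rho_k$-square contains either no members of $\mathcal T$ or between $n_k$ and $2n_k$ of them. Let $f_J$ be the sum of the $f_\tau$ with $\tau\in\mathcal T$, $\tau\subset J$. For a $\rho_k$-square $J$, rescaling (1.6) gives
\[
\int|f_J|^{14}\ll\rho_k^{2+\lambda}\delta^{-2-\lambda-\ve}n_k^6. \tag{1.7}
\]
Define
\[
S_k=\sup\int|f_J(x)|^8|f_{J'}(x+y)|^6\,dx,
\]
where the supremum is over $y\in\R^7$ and over $\rho_k$-squares $J,J'$ at distance at least $\rho$. Translation changes neither spectra nor norms, so we suppress $y$. We claim that for $k<N$, with $m=2n_k/n_{k+1}$,
\[
S_k\lesssim\Big(\frac{\rho_k^2}{\rho_{k+1}^2}\,m^6S_{k+1}\Big)^{1/3}\big(\rho_k^{2+\lambda}\delta^{-2-\lambda}n_k^6\big)^{2/3}. \tag{1.8}
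\]
By H\"older's inequality,
\[
\int|f_J|^8|f_{J'}|^6\le\Big(\int|f_J|^2|f_{J'}|^{12}\Big)^{2/5}\Big(\int|f_J|^{12}|f_{J'}|^2\Big)^{3/5},
\]
so by symmetry it is enough to bound $\int|f_J|^2|f_{J'}|^{12}$. Put $r=\rho_{k+1}=\rho_k^3$. Let $I\subset J$ and $I'\subset J'$ run over the $r$-squares that contain members of $\mathcal T$. There are at most $m$ of each kind.

Let $p$ be a component of $(z-z_{J'})|z-z_{J'}|^2$. Then $\xi(p)=O(r)$ on $U_{J'}$, while $\xi(p)=p(z_I)+O(r)$ on $U_I$. By (1.4), the integral $\int f_{I_1}\overline{f_{I_2}}\,|f_{J'}|^{12}$ with $I_1,I_2\subset J$ vanishes unless $|z_{I_1}-z_{I_2}|\ll\rho^{-2}r$. Therefore
\[
\int|f_J|^2|f_{J'}|^{12}\lesssim\sum_I\int|f_I|^2|f_{J'}|^{12}
\le\sum_I\Big(\int|f_I|^6|f_{J'}|^8\Big)^{1/3}\Big(\int|f_{J'}|^{14}\Big)^{2/3}. \tag{1.9}
\]

Now fix $I$. Identify $\PP(z_I)$ with a subspace $\mathcal W\subset\R^7$ by writing $p=p(0)+v\cdot\Phi$. By (1.3), the function $v\mapsto|f_I(x+v)|^6$ on $\mathcal W$ has spectrum in a ball of radius $O(r^2)$ about $0$. Let $\eta$ be a dilate of a fixed Schwartz function on $\mathcal W$, with spectrum in the ball of radius $r^2$ and normalized by $\int|\eta|^8=1$. A smooth reproducing kernel for the former ball is majorized by a combination of translates of $|\eta|^8$ whose coefficients have bounded sum. Hence
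\[
\int|f_I|^6|f_{J'}|^8\ll\sup_y\int|f_I(x+y)|^6\int_{\mathcal W}|f_{J'}(x+v)\eta(v)|^8\,dv\,dx. \tag{1.10}
\]

Consider a square of side $s$ in $J'$, and use the coordinates (1.5) attached to its center. By (1.3), the spectra of the functions $f_{I'}(x+\cdot)\eta$ belonging to this square lie within $O(\rho^{-O(1)}(s^3+r^2))$ of the quadratic surface in (1.2). Thus (1.2), rescaled, decouples the square into squares of any dyadic side $s'\ge\max(s^{3/2},r)$. This is the device of \cite{PS}. We use it three times, passing through the sides $\rho_k,\rho_k^{3/2},\rho_k^2,\rho_k^3$, and then apply H\"older's inequality in $I'$. The inner integral in (1.10) becomes
\[
\lesssim(\rho_k/r)^2m^2\sum_{I'}\int_{\mathcal W}|f_{I'}(x+v)\eta(v)|^8\,dv.
\]
It follows that $\int|f_I|^6|f_{J'}|^8\lesssim(\rho_k/r)^2m^3S_{k+1}$. Inserting this and (1.7) in (1.9) proves (1.8).

Write $S_k=t_k\,\rho_k^2\delta^{-2-\lambda}n_k^6$. Then $t_N\lesssim1$ by (1.7), and (1.8) reads $t_k\lesssim t_{k+1}^{1/3}\rho_k^{2\lambda/3}$. Since $\rho_k^{3^{-k}}=\rho$ and $\sum3^{-k}<2$, we obtain
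\[
t_0\ll\rho^{2N\lambda/3-C}\delta^{-\ve}
\]
with $C$ independent of $N$.

Finally we use the dichotomy of \cite{BG}. At each point, either one $\rho$-square and its neighbors dominate the sum, or two squares at distance at least $\rho$ both come within a factor $\rho^2$ of the largest term. With (1.7) this gives
\[
\int\Big|\sum_{\tau\in\mathcal T}f_\tau\Big|^{14}\ll\sum_J\int|f_J|^{14}+\rho^{-C}S_0
\ll\big(\rho^2+\rho^{2N\lambda/3-C'}\big)\delta^{-2-\lambda-\ve}|\mathcal T|^6.
\]
For large $N$ the bracket is $O(\rho^2)=O(\delta^{2\cdot3^{-N}})$. This contradicts the definition of $\lambda$. \qed

\section{A mean value theorem}

Write $y=(y',y_3)\in\R^2\times\R$ and $P(y)=y_3-|y'|^2$. Let $G$ be the group of affine maps of $\R^3$ with determinant $1$. The function $P$ is preserved by the rotations $r_\vartheta$ about the $y_3$-axis and by the maps
\[
g_z(y)=\big(y'-z,\ y_3-2z\cdot y'+|z|^2\big),\qquad z\in\R^2,
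\]
which satisfy $g_zg_{z'}=g_{z+z'}$.

Fix $a>0$. Let $X$ be the space of affine lattices $\Lambda=L+y_0$ of density $a$ (that is, of covolume $1/a$), with its $G$-invariant probability measure $\mu$. No constant below depends on $a$. Put
\[
\D(\Theta;\Lambda)=\sum_{y\in\Lambda}\Theta(y)-a\int\Theta .
\]
For Schwartz $\Theta$ this equals $a\sum_{\xi\in L^*\setminus0}\widehat\Theta(\xi)e(\xi\cdot y_0)$, where $L^*$ is the dual lattice. For bounded integrable $\Theta\ge0$, the mean value formulas of Siegel \cite{S} and Rogers \cite{R} give
\[
\int\sum_{L\setminus0}\Theta\,d\mu=a\int\Theta,\qquad
\int\Big(\sum_{L\setminus0}\Theta\Big)^2d\mu\le\Big(a\int\Theta\Big)^2+C\|\Theta\|_\infty\,a\int\Theta. \tag{2.1}
\]

Our weights are built from the sparser of $\Lambda$ and $L^*$:
\[
\begin{aligned}
V(\Lambda)&=\sum_{y\in\Lambda}\la y\ra^{-20}, & W&=V+V^{7/3} &&\text{if }a\le1,\\
V(\Lambda)&=a\sum_{\xi\in L^*\setminus0}\la\xi\ra^{-20}, & W&=V^{7/3} &&\text{if }a>1.
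\end{aligned}
\]
Uniformly for $\Theta$ in a bounded subset of the Schwartz space,
\[
\D(\Theta;\Lambda)\ll V(\Lambda)+\min(a,1),\qquad\text{and}\qquad
\D(\Theta;\Lambda)\ll V(\Lambda)\ \text{ if }\int\Theta=0. \tag{2.2}
\]

Let $E(L)=\sum_{y\in L\setminus0}|y|^{-7/3}\la y\ra^{-2}$. Then $V\le aE(L^*)$ if $a>1$, and in both cases
\[
W\ll \mathbf 1_{a\le1}V+E(L)+a^{7/3}E(L^*). \tag{2.3}
\]
To check this, let $\lambda_j$ and $\lambda_j^*$ be the successive minima of $L$ and $L^*$. The theorems of Minkowski and Mahler (see \cite{Ca}) give $\lambda_1\lambda_2\lambda_3\asymp1/a$ and $\lambda_3\lambda_1^*\asymp1$. So any unit ball contains
\[
\ll\prod_j(1+1/\lambda_j)\ll1+a+1/\lambda_1+a/\lambda_1^*
\]
points of $\Lambda$. If $a\le1$, it follows that either $V\ll1$, or $V\ll1/\lambda_1$ with $\lambda_1\le1$, or $V\ll a/\lambda_1^*$ with $\lambda_1^*\le1$. Each alternative implies (2.3). If $a>1$, apply the same argument to $L^*$ and $V/a$.

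Fix a Schwartz function $\psi$ on $\R^3$ with spectrum in $\{|\xi_3|\asymp1\}$. For a square $I\subset\R^2$ and a measurable function $c$ with $|c|\le1$, define
\[
f_I(\Lambda)=\int_Ic(z)\,\D(\psi;g_z\Lambda)\,dz,\qquad
v_I(\Lambda)=\int_IV(g_z\Lambda)\,dz,\qquad w_I(\Lambda)=\int_IW(g_z\Lambda)\,dz.
\]
Thus $f_I$ is an oscillating count of the points of $\Lambda$ near the part of the paraboloid $P=0$ over $I$. By (2.2), $f_I\ll v_I$.

\begin{theorem}
Let $a_*=\min(a^2,a^{4/3})$. If $I$ has side $\ell\ge1$ and $a\ell^2\ge1$, then
\[
\int_X\frac{|f_I|^{14}}{w_I^5}\,d\mu\ll a_*\,\ell^{4+\ve}. \tag{2.4}
\]
\end{theorem}

We first describe how $f_I$ varies under small motions. For $p\in\PP$ write
\[
p(z)=p_0+p_1\cdot z+z^Tp_2z+(p_3\cdot z)|z|^2,\qquad \|p\|=\sum_j\ell^j|p_j|,
\]
with $p_2$ symmetric. With $\beta=\frac14\operatorname{tr}p_2$, the affine vector field
\[
Z_p(y)=\Big(-\tfrac12(p_2-\beta)y'-\tfrac12y_3p_3,\ \ p_0+p_1\cdot y'+\beta y_3\Big)
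\]
is divergence free and satisfies $(Z_pP)(z,|z|^2)=p(z)$. Let $h_p=\exp Z_p\in G$ if $(1+\|p\|)^2\le c_0\ell$, where $c_0$ is a small constant. Otherwise let $h_p$ be the identity.

Let $|z|\le10\ell$. Substituting $g_z^{-1}y=(z+y',|z|^2+2z\cdot y'+y_3)$ shows that the image of $Z_p$ under $g_z$ is the constant field $p(z)e_3$ plus an affine field with coefficients $O(\|p\|/\ell)$. So in the first case $g_zh_pg_z^{-1}$ is the translation by $p(z)e_3$, followed by a map $h'\in G$ within $O((1+\|p\|)^2/\ell)$ of the identity.

For a square $J\subset\{|z|\le10\ell\}$ put
\[
\tilde f_J(p;\Lambda)=\int_Jc(z)\,\D\big(\psi;g_z\Lambda+p(z)e_3\big)\,dz.
\]
We have $V(\Lambda+ue_3)\le\la u\ra^{20}V(\Lambda)$, so $\tilde f_J\ll(1+\|p\|)^{20}v_J$. Applying (2.2) to $\psi\circ h'-\psi$ gives
\[
f_J(h_p\Lambda)=\tilde f_J(p;\Lambda)+O\big((1+\|p\|)^{22}\,v_J(\Lambda)/\ell\big). \tag{2.5}
\]
When $(1+\|p\|)^2>c_0\ell$, this holds trivially. By Poisson summation, $\tilde f_J(\cdot;\Lambda)$ is an absolutely convergent superposition of the characters
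\[
p\mapsto e\big(\xi_3\,p(z)\big),\qquad z\in J,\quad\xi\in\operatorname{supp}\widehat\psi. \tag{2.6}
\]

\medskip\noindent
{\bf Proof of Theorem 2.}
Let $Q$ be a large power of $2$, depending on $\ve$. Dependence of constants on $Q$ will always be indicated. After splitting $\psi$ into $O(Q^3)$ pieces, we may assume that $\xi_3=r_0+O(Q^{-3})$ on its spectrum, where $|r_0|\asymp1$. The error in (2.5) is then $O_Q$.

If $a\le1$, we also replace $\la y\ra$ by $\la y/Q^3\ra$ in the definition of $V$. This changes $V$ and $W$ by factors $O_Q(1)$. In this case
\[
v_J=\sum_{y\in\Lambda}\chi_J(y),\qquad\chi_J(y)=\int_J\la g_zy/Q^3\ra^{-20}dz,
\]
with $\chi_J\ll_Q1$ and $\int\chi_J\ll_Q|J|$. Let $\pi_J$ be the sum of $\chi_J(y)\chi_J(\tilde y)$ over ordered pairs of distinct points of $\Lambda$, and let $\pi_J'$ be the corresponding sum over triples. Then
\[
v_J^2\le\pi_J+O_Q(v_J),\qquad v_J^3\le\pi_J'+O_Q(v_J^2). \tag{2.7}
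\]
In particular $v_J\ll_Q1$ where $\pi_J<1$. Put $u_J=\min(1,\pi_J)$ if $a\le1$, and $u_J=1$ if $a>1$. This factor removes the contribution of isolated lattice points, for which Theorem 1 would be wasteful.

By the description of $g_zh_pg_z^{-1}$ above, applied term by term,
\[
\text{replacing $\Lambda$ by $h_p\Lambda$ changes $w_J$ and $u_J$ by factors at most } C(1+\|p\|/Q^3)^{C}, \tag{2.8}
\]
with $C$ independent of $Q$.

Next we bound the error terms. If $J\subset I$ and $I$ has side $\ell\ge1$, then
\[
\int(v_J/\ell)^{14}w_J^{-5}u_I\,d\mu\ll_Qa_*\ell^4. \tag{2.9}
\]
Indeed, H\"older's inequality gives $w_J\ge v_J^{7/3}\ell^{-8/3}$, so the integrand is at most $v_I^{7/3}\ell^{-2/3}u_I$. For $a>1$ this is at most $\ell^2w_I$, and $\int W\,d\mu\ll a^{4/3}$ by (2.1) and (2.3). For $a\le1$, (2.7) gives
\[
v_I^{7/3}\ell^{-2/3}u_I\le(v_I^2+v_I^3\ell^{-2})u_I\ll_Q\pi_I+\pi_I'\ell^{-2},
\]
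while (2.1) gives
\[
\int\pi_I\,d\mu\ll_Qa^2\ell^4,\qquad\int\pi_I'\,d\mu\ll_Qa^3\ell^6+a^2\ell^4. \tag{2.10}
\]
This proves (2.9).

For any $\ell\ge1$ define
\[
A(\ell)=\sup_c\int|f_I|^{14}w_I^{-5}u_I\,d\mu,
\]
where $I$ has side $\ell$. By invariance of $\mu$ the position of $I$ is irrelevant, and we take $I=[0,\ell]^2$. For $\ell\le Q$, (2.9) gives $A(\ell)\ll_Qa_*$. For $\ell>Q$ we claim that
\[
A(\ell)\le C_\ve Q^{4+\ve}A(\ell/Q)+O_Q(a_*\ell^4). \tag{2.11}
\]

Divide $I$ into $Q^2$ equal squares $J$. To $x\in\R^7$ attach $p\in\PP$ by $p(\ell z)=r_0^{-1}x\cdot\Phi(z)$, so that $\|p\|\asymp|x|$. For $|x|\le Q^3$, the invariance of $\mu$ under $h_p$, together with (2.5), (2.8) and (2.9), gives
\[
\int|f_I|^{14}w_I^{-5}u_I\,d\mu\ll\int|\tilde f_I(p;\cdot)|^{14}w_I^{-5}u_I\,d\mu+O_Q(a_*\ell^4). \tag{2.12}
\]

Fix a Schwartz function $\eta_0$ on $\R^7$ with bounded spectrum and $|\eta_0|\ge1$ on the unit ball. By (2.6), the function $x\mapsto\tilde f_J(p;\Lambda)\eta_0(x/Q^3)$ has spectrum within $O(Q^{-3})$ of $\Phi(J/\ell)$. Put
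\[
\alpha_J(\Lambda)^{14}=Q^{-21}\int|\tilde f_J(p;\Lambda)\,\eta_0(x/Q^3)|^{14}dx.
\]
Theorem 1 with $\delta=1/Q$, followed by H\"older's inequality, gives for each $\Lambda$
\[
Q^{-21}\int_{|x|\le Q^3}|\tilde f_I(p;\Lambda)|^{14}dx\ll Q^{2+\ve}\Big(\sum_J\alpha_J^{7/3}\Big)^6
\le Q^{2+\ve}\,w_I^5\sum_J\alpha_J^{14}w_J^{-5}.
\]
Average (2.12) over $x$ and insert this bound. Then use (2.5), (2.8), (2.9) and invariance again to return from $\tilde f_J$ to $f_J$. The powers of $1+\|p\|/Q^3$ are absorbed by $\eta_0$. We obtain
\[
\int|f_I|^{14}w_I^{-5}u_I\,d\mu\ll Q^{2+\ve}\sum_J\int|f_J|^{14}w_J^{-5}u_I\,d\mu+O_Q(a_*\ell^4).
\]
In each integral on the right, the set $\{u_J=1\}$ contributes at most $A(\ell/Q)$. On its complement we have $a\le1$ and $|f_J|^{14}w_J^{-5}\ll_Qv_J^9\ll_Q1$. By (2.10), the complement therefore contributes $O_Q(a^2\ell^4)$. This proves (2.11).

Choose $Q$ with $Q^\ve\ge C_\ve$. Iteration gives $A(\ell)\ll a_*\ell^{4+2\ve}$. It remains, when $a\le1$, to add the contribution of the set $\{\pi_I<1\}$ to (2.4). There the integrand is $\ll v_I^9\ll v_I$, and $\int v_I\,d\mu\ll a\ell^2\le a^2\ell^4$. \qed

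\medskip
We now pass from the integral over $X$ to a sum over given lattices. Let $\ell$ be large, put $R=\ell^\ve$ with $\ve<\frac14$, and let
\[
\mathcal U=\{h_p\,g_z\,r_\vartheta:\ \|p\|\le R,\ |z|\le\ell,\ \vartheta\in\R/2\pi\Z\}\subset G.
\]
Let $D=\operatorname{diag}(\ell,\ell,\ell^2)$. Then
\[
D^{-1}h_pg_zr_\vartheta D=\exp(Z_{p^*})\,g_{z/\ell}\,r_\vartheta,
\]
where $p^*(z)=\ell^{-2}p(\ell z)$ has coefficients $O(R\ell^{-2})$. In particular, for $h,h'\in\mathcal U$,
\[
D^{-1}h^{-1}h'D=g_zr_\vartheta+O(R\ell^{-2})\quad\text{for some $\vartheta$ and some }|z|\ll1. \tag{2.13}
\]

Since $Z_pP=p$ on the paraboloid, the fields $Z_p$ form a complement, in the $11$-dimensional Lie algebra of $G$, to the Lie algebra of $\{g_zr_\vartheta\}$. So $(p^*,z/\ell,\vartheta)$ are coordinates on $D^{-1}\mathcal UD$, in which Haar measure has density $\asymp1$. The map $h\mapsto DhD^{-1}$ multiplies Haar measure by $\ell^4$. Hence $\mathcal U$ has Haar measure $\asymp\ell^4(R\ell^{-2})^8\ge\ell^{-12}$, and averaging in $(p,z,\vartheta)$ is comparable to averaging over $\mathcal U$. The Haar covolume of the stabilizer of an affine lattice is a constant multiple of $1/a$. Thus for any $\Psi\ge0$ on $X$ and any $\Lambda_0\in X$,
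\[
\frac1{|\mathcal U|}\int_{\mathcal U}\Psi(h\Lambda_0)\,dh\ll\frac{\ell^{12}}a\int_X\Psi(\Lambda)\,\#\{h\in\mathcal U:h\Lambda_0=\Lambda\}\,d\mu(\Lambda). \tag{2.14}
\]

Fix a smooth radial function $\eta$ on $\R^2$, supported in the unit disc, with $\int\eta=1$. Call $\Xi$ a \emph{patch function} if
\[
\Xi(y)=\int\eta(y'-z)\,b\big(z,P(y)\big)\,dz,
\]
where $b(z,u)$ vanishes for $|z|>\ell$, has its spectrum in $u$ contained in a fixed compact subset of $\R\setminus0$, and satisfies $\partial_z^\alpha b\ll_K\ell^{-|\alpha|}\la u\ra^{-K}$ for $|\alpha|\le3$ and all $K$.

\begin{corollary}
Assume $a\ell^2\ge1$. Let $\Xi_i$ be patch functions, and let $\Lambda_i\in X$ and $m_i\ge1$ satisfy
\[
\sum_im_i^{-1}\,\#\{h\in\mathcal U:h\Lambda_i=\Lambda\}\le B\qquad\text{for all }\Lambda\in X. \tag{2.15}
\]
Let $v_i$ and $w_i$ be the integrals of $V(g_z\Lambda_i)$ and $W(g_z\Lambda_i)$ over $|z|\le6\ell$. Then, with $C$ absolute,
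\[
\sum_i|\D(\Xi_i;\Lambda_i)|\ll R^C\Big[B\,\frac{a_*}a\,\ell^{16}\Big(\sum_iw_i\Big)^5\Big(\sum_im_i\Big)^8\Big]^{\frac1{14}}+\frac{R^C}\ell\sum_iv_i. \tag{2.16}
\]
\end{corollary}

\begin{proof}
Take $\psi(y)=\eta(y')k_0(P(y))$, where $\widehat{k_0}\in C_c^\infty(\R\setminus0)$ equals $1$ on the compact set above. Take $I=[-3\ell,3\ell]^2$. Let $c$ range over the functions supported in $I$ with $|\partial^\alpha c|\le\ell^{-|\alpha|}$ for $|\alpha|\le3$, and put $\Psi=\sup_c|f_I|\,w_I^{-5/14}$. Expanding $c$ in a Fourier series on $I$ and applying Theorem 2 gives
\[
\int\Psi^{14}d\mu\ll a_*\ell^{4+\ve}. \tag{2.17}
\]

We have $b(z,P)=\int k_0(P+u)\,b(z,-u)\,du$. So $\D(\Xi;\Lambda)$ is the integral in $u$ of $\tilde f_I(u;\Lambda)$, formed with $c=b(\cdot,-u)$ and evaluated at the constant polynomial $u$. By (2.6), $\tilde f_I(\cdot;\Lambda)$ has bounded spectrum relative to the norm $\|p\|$, so it is reproduced by a Schwartz kernel. Normalizing $dp$ so that the unit ball has measure $1$, we get
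\[
\D(\Xi;\Lambda)\ll_K\int_{\PP}\sup_c|\tilde f_I(p;\Lambda)|\,(1+\|p\|)^{-K}dp.
\]
For large $K$ the range $\|p\|>R$ contributes $O(v_I/\ell)$. In the remaining range we use (2.5) and $w_I(h_p\Lambda)\ll R^Cw_I(\Lambda)$. This gives
\[
\D(\Xi;\Lambda)\ll R^C\Big(w_I(\Lambda)^{5/14}\int_{\|p\|\le R}\Psi(h_p\Lambda)\,dp+\frac{v_I(\Lambda)}\ell\Big).
\]

The argument is unchanged if $b$ is supported in $|z|\le2\ell$. We may therefore apply it to $\D(\Xi_i\circ s^{-1};s\Lambda_i)=\D(\Xi_i;\Lambda_i)$, for $s=g_zr_\vartheta$ with $|z|\le\ell$. Averaging over $s$,
\[
\D(\Xi_i;\Lambda_i)\ll R^C\big(w_i^{5/14}\Psi_i+v_i/\ell\big),\qquad
\Psi_i^{14}=\frac1{|\mathcal U|}\int_{\mathcal U}\Psi(h\Lambda_i)^{14}dh.
\]
By (2.14), (2.15) and (2.17), $\sum_i\Psi_i^{14}/m_i\ll Ba_*a^{-1}\ell^{16+\ve}$. H\"older's inequality with exponents $14$, $\frac{14}5$, $\frac{14}8$ now gives (2.16).
\end{proof}

\section{Application to thin shells}

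Let $H$ be the gauge function of $\Omega$, so that $t\Omega=\{H\le t\}$. Let $k$ be a Schwartz function on $\R$ with $\widehat k\in C_c^\infty(\R\setminus0)$. For large $T$ we estimate
\[
\Sigma_M=\D\big(k(M(T-H));\,\Z^3+x_0\big),\qquad T^{2/5}\ll M\ll T^{3/5}. \tag{3.1}
\]
All estimates are uniform in $x_0$. The parameters are
\[
F=MT,\qquad a=\frac T{M^2}=\frac{T^3}{F^2},\qquad\ell=F^{1/6},\qquad\sigma=c_1\ell^{-2}, \tag{3.2}
\]
where $c_1>0$ is a small constant. Note that $a\ell^2\gg T^{1/3}$.

Take finitely many smooth functions $\zeta$, each supported in a small ball, whose sum is $1$ near $\partial\Omega$. Inserting the factors $\zeta(x/T)$ changes (3.1) by $O(1)$. We treat one of them. After permuting the coordinates and changing signs, we have in a larger ball
\[
1-H(x)=\kappa(x)\big(x_3-\varphi(x')\big),
\]
where $\kappa>0$ and $\varphi$ are smooth and $\nabla^2\varphi$ is positive definite. Insert a further smooth partition of unity $\sum_i\chi((x'/T-s_i)/\sigma)$, with $\chi$ compactly supported and $s_i\in\sigma\Z^2$. There are $O(\ell^4)$ relevant indices $i$.

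Put
\[
\omega_i=\nabla\varphi(s_i),\qquad Q_i=\tfrac12\nabla^2\varphi(s_i),\qquad q_i=(\det Q_i)^{-1/4}.
\]
The slopes $\omega_i$ are bounded and $\gg\sigma$ apart. Define an affine map $y=A_ix$ by
\[
y'=(q_iFQ_i)^{1/2}\Big(\frac{x'}T-s_i\Big),\qquad
y_3=q_iF\Big(\frac{x_3}T-\varphi(s_i)-\omega_i\cdot\Big(\frac{x'}T-s_i\Big)\Big).
\]
Its determinant is $1/a$, so $\Lambda_i=A_i(\Z^3+x_0)$ belongs to $X$. With $s_i(z)=s_i+(q_iFQ_i)^{-1/2}z$ we have $x'/T=s_i(y')$ and
\[
M\big(T-H(x)\big)=q_i^{-1}\kappa(x/T)\big(P(y)-e_i(y')\big). \tag{3.3}
\]
Here $e_i$ is the Taylor remainder. It vanishes to third order at $0$, and its derivatives of order $j\ge3$ are $O(F^{1-j/2})$. By the choice of $\ell$, we have $\partial^\alpha e_i(z)\ll\ell^{-|\alpha|}$ for $|z|\ll\ell$.

Let $\Theta_i(y)$ be the $i$th piece of the test function, written in the coordinates $y$. Let $\zeta_i$ and $\kappa_i$ be the values of $\zeta$ and $\kappa/q_i$ at $(s_i,\varphi(s_i))$. If $c_1$ is small,
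\[
b_i(z,u)=\zeta_i\,\chi\big((s_i(z)-s_i)/\sigma\big)\,k\big(\kappa_i(u-e_i(z))\big)
\]
defines a patch function $\Xi_i$. We have $\Theta_i-\Xi_i=\int_{|z|\le2\ell}\Theta_{i,z}\circ g_z\,dz$, where
\[
\Theta_{i,z}(y)=\eta(y')\big(\Theta_i(g_z^{-1}y)-b_i(z,P(y))\big).
\]
On the support of $\eta$, replacing $z+y'$ by $z$ in $e_i$ and in the cutoff $\chi$ produces errors $O(1/\ell)$, together with all their derivatives. Freezing $\zeta$ and $\kappa$ produces errors $O(\sigma\la y\ra)$. So the functions $\ell\,\Theta_{i,z}$ lie in a bounded subset of the Schwartz space. By (2.2),
\[
\sum_i|\D(\Theta_i-\Xi_i;\Lambda_i)|\ll\ell^{-1}\Big(\sum_iv_i+F\min(a,1)\Big). \tag{3.4}
\]
It remains to estimate the quantities in Corollary 3.

\medskip
We begin with the second spacing problem. For a large constant $C$, let $m_i$ be the number of $n\in\Z^3$ with
\[
|n'|\le CR\ell^2/M,\qquad|n_3-\omega_i\cdot n'|\le CR/M. \tag{3.5}
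\]
We claim that (2.15) holds with $B\ll R^9$.

Let $N_\omega$ be the shear $x\mapsto(x',x_3+\omega\cdot x')$. The linear part of $D^{-1}A_i$ is
\[
\frac{\ell^2}T\operatorname{diag}\big((q_iQ_i)^{1/2},\,q_i\ell^2\big)\,N_{\omega_i}^{-1}. \tag{3.6}
\]
Fix one solution $(j,h')$ of $h'\Lambda_j=\Lambda$ with $h'\in\mathcal U$, and let $(i,h)$ be any solution. Then $A_i^{-1}h^{-1}h'A_j$ preserves $\Z^3+x_0$, so its linear part $\gamma$ is an integer matrix. The linear part of $g_zr_\vartheta$ is block lower triangular. Hence (2.13) and (3.6) give
\[
\gamma N_{\omega_j}=N_{\omega_i}\begin{pmatrix}U&O(R)\\O(\sigma)&O(1)\end{pmatrix},
\]
where $U$ is a $2\times2$ matrix with $U,U^{-1}=O(1)$. There are therefore $O(R^9)$ possibilities for $\gamma$. The first two columns of $\gamma N_{\omega_j}$ consist of the blocks $U$ and $\omega_i^TU+O(\sigma)$. So $\gamma$ determines $\omega_i$ up to $O(\sigma)$, which leaves $O(1)$ choices for $i$.

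Given $\gamma$ and $i$, the linear part of $h$ is determined. If $h_1,h_2$ are two such solutions, then $h_1^{-1}h_2$ is a translation preserving $\Lambda_i$. In (2.13) this forces $|z|\ll R\ell^{-2}$, so $D^{-1}h_1^{-1}h_2D$ is a translation by $O(R\ell^{-2})$. By (3.6), it comes from a vector $n$ satisfying (3.5). Thus there are at most $m_i$ choices for $h$, and the claim follows.

To sum the $m_i$, fix $n'\ne0$ as in (3.5). The second condition there determines $n_3$. Since $\sigma|n'|\ll R/M$, it also implies that $\omega\cdot n'$ is within $O(R/M)$ of an integer on the whole $\sigma$-disc about $\omega_i$. The bounded $\omega$ with this property have measure $O(R/M)$. Hence $n'$ occurs for $O(\ell^4R/M)$ indices $i$. As $\ell^4\ll M^{7/3}$ by (3.1), we conclude that
\[
\sum_im_i\ll\ell^4\big(1+R^3\ell^4M^{-3}\big)\ll R^3\ell^4. \tag{3.7}
\]

\medskip
We turn to the weights. Let $L_{i,z}$ be the lattice of translations of $g_z\Lambda_i$. It is the image of $\Z^3$ under
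\[
n\mapsto y=\big((q_iFQ_i)^{1/2}n'/T,\ q_iM(n_3-\omega\cdot n')\big),\qquad
\omega=\omega_i+2(q_iF)^{-1/2}Q_i^{1/2}z.
\]
Put $Y=(T/M)^{1/2}$. This vector $y$, and the vector $\xi\in L_{i,z}^*$ corresponding to $n$, satisfy
\[
|y|\gg\frac{|n|}Y+M|n_3-\omega\cdot n'|,\qquad|\xi|\gg\frac{|n|}M+Y|n'+n_3\omega|.
\]
For $|z|\le6\ell$ the point $\omega$ stays within $O(\sigma)$ of $\omega_i$. So $\sum_i\int dz$ is majorized by $F\int_{|\omega|\ll1}d\omega$. Within this bounded range, the set where $|n_3-\omega\cdot n'|\le r$ has measure $O(r/|n|)$, and the set where $|n'+n_3\omega|\le r$ has measure $O(r^2/|n|^2)$. Therefore
\[
\begin{aligned}
\sum_i\int_{|z|\le6\ell}E(L_{i,z})\,dz&\ll F\sum_{n\ne0}\frac1{M|n|}\Big(\frac{|n|}Y\Big)^{-4/3}\la n/Y\ra^{-2}\ll\frac{FY^2}M=Fa,\\
\sum_i\int_{|z|\le6\ell}E(L^*_{i,z})\,dz&\ll F\sum_{n\ne0}\frac1{Y^2|n|^2}\Big(\frac{|n|}M\Big)^{-1/3}\la n/M\ra^{-2}\ll\frac{FM}{Y^2}=\frac Fa.
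\end{aligned}
\tag{3.8}
\]
For $a>1$, (2.3) and (3.8) give
\[
\sum_iv_i\ll F,\qquad\sum_iw_i\ll Fa^{4/3}. \tag{3.9}
\]

For $a\le1$ we also need the weighted number of lattice points in the shell. Put
\[
\nu=1+\frac M{T^2}\sum_{x\in\Z^3+x_0}\big\la M(T-H(x))\big\ra^{-8}. \tag{3.10}
\]
If $y=g_zA_ix$ and $|z|\le6\ell$, then $M(T-H(x))\ll\la y\ra^2$. This follows from (3.3) when $|y|$ is less than a small multiple of $F^{1/2}$. For larger $y$ it follows from the Lipschitz continuity of $H$, which gives the bound $O(F^{1/2}|y|)$. Thus
\[
\la y\ra^{-20}\ll\la y'\ra^{-4}\big\la M(T-H(x))\big\ra^{-8}.
\]
Moreover $|y'|\asymp F^{1/2}|x'/T-s_i(z)|$, so $\sum_i\int\la y'\ra^{-4}dz\ll1$ for each $x$. Since $T^2/M=Fa$, we get $\sum_iv_i\ll Fa\nu$. With (2.3) and (3.8), this gives
\[
\sum_iv_i\le\sum_iw_i\ll Fa\nu\qquad(a\le1). \tag{3.11}
\]

\medskip
We insert these estimates in (2.16). By (3.7), $\ell^{16}(\sum m_i)^8\ll R^{24}F^8$. Up to a power of $R$, the square bracket in (2.16) is therefore at most
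\[
\begin{aligned}
F^8a^{1/3}(Fa^{4/3})^5&=F^{13}a^7=T^{20}/M&&\text{if }a>1,\\
F^8a\,(Fa\nu)^5&=F^{13}a^6\nu^5=T^{19}M\nu^5&&\text{if }a\le1.
\end{aligned}
\]
The last term of (2.16) and the error (3.4) are $\ll R^CF/\ell\le R^CT^{5/4}$ in the first case. In the second they are $\ll R^CFa\nu/\ell\le R^CT^{5/4}\nu$. We have proved the following.

\begin{theorem}
With the notation (3.1) and (3.10),
\[
\Sigma_M\ll
\begin{cases}
T^{\frac{10}7+\ve}M^{-\frac1{14}}&\text{if }T^{2/5}\ll M<T^{1/2},\\[2pt]
T^{\frac{19}{14}+\ve}M^{\frac1{14}}\nu^{\frac5{14}}+T^{\frac54+\ve}\nu&\text{if }T^{1/2}\le M\ll T^{3/5}.
\end{cases}
\]
In particular, throughout the range (3.1),
\[
\Sigma_M\ll T^{\frac75+\ve}\nu^{\frac5{14}}+T^{\frac54+\ve}\nu. \tag{3.12}
\]
\end{theorem}

\section{Bounding the lattice point discrepancy}

We now prove Theorem 5. Let $\theta\le2$ be the infimum of the exponents for which $\Delta(T)\ll T^\theta$ holds uniformly in $x_0$. Suppose that $\theta>\frac75$.

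The number of $x\in\Z^3+x_0$ with $|H(x)-T|\le r$ is $\ll(T+r)^2r+(T+r)^{\theta+\ve}$. Summing over $r=2^j/M$, we find in the range (3.1) that
\[
\nu\ll1+MT^{\theta-2+\ve}\ll T^{\theta-\frac75+\ve}.
\]
So (3.12) gives
\[
\Sigma_M\ll T^{\theta'+\ve},\qquad
\theta'=\max\Big\{\frac75+\frac5{14}\Big(\theta-\frac75\Big),\ \theta-\frac3{20}\Big\}<\theta. \tag{4.1}
\]

Extend $\Delta$ by $0$ to negative arguments. Let $\varrho$ be a Schwartz function such that $\widehat\varrho$ is supported in $[-1,1]$ and equals $1$ on $[-\frac12,\frac12]$. Put $\varrho_M(u)=M\varrho(Mu)$ and $K(u)=\int_{-\infty}^u\varrho$. Then
\[
\Delta*\varrho_M(T)=\D\big(K(M(T-H));\,\Z^3+x_0\big).
\]
Hence $\Delta*\varrho_M-\Delta*\varrho_{M/2}=\Sigma_M$, formed with $k(u)=K(u)-K(u/2)$. This $k$ has spectrum in $\{\frac14\le|r|\le1\}$.

For $M\asymp T^{2/5}$ we use Poisson summation directly. After a negligible modification where $H\le T/2$, the function $K(M(T-H))$ is smooth, and its Fourier transform is negligible for $|n|>MT^\ve$. For the other $n\ne0$ we use Hlawka's bound $\widehat{1_{t\Omega}}(n)\ll t|n|^{-2}$ from \cite{Hl}. This gives
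\[
\Delta*\varrho_M(T)\ll MT^{1+\ve}\ll T^{\frac75+\ve}.
\]
Adding $O(\log T)$ instances of (4.1), we obtain
\[
\Delta*\varrho_M(T)\ll T^{\theta'+\ve}\qquad\text{whenever }M\asymp T^{3/5}. \tag{4.2}
\]

It remains to remove the smoothing. Let $\varrho^+\ge0$ be a Schwartz function with integral $1$ and spectrum in $[-\frac12,\frac12]$. Since $\varrho_M^+=\varrho_M*\varrho_M^+$, the bound (4.2) also holds for $\Delta*\varrho^+_M$. Take $M=T^{3/5}$ and $\delta=T^\ve/M$. The number of lattice points in $t\Omega$ increases with $t$, and $\varrho_M^+$ has negligible tails outside $[-\delta,\delta]$. Therefore
\[
\Delta*\varrho_M^+(T-\delta)-O(T^2\delta)\le\Delta(T)\le\Delta*\varrho_M^+(T+\delta)+O(T^2\delta).
\]
As $T^2\delta=T^{7/5+\ve}$, it follows that $\Delta(T)\ll T^{\theta'+\ve}$, uniformly in $x_0$. This contradicts the definition of $\theta$, and Theorem 5 is proved. \qed

\section{Further comments}

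Theorem 5 applies to every ellipsoid, rational or not. The Laplace eigenvalues of a flat torus $\R^3/L$ are the numbers $4\pi^2|\xi|^2$ with $\xi\in L^*$, and counting them is the lattice point problem for an ellipsoid. This gives the following form of Weyl's law.

\medskip\noindent
{\bf Theorem 6.} {\sl On any flat three-dimensional torus of volume $v$, the number of Laplace eigenvalues not exceeding $T^2$ is}
\[
\frac{v}{6\pi^2}\,T^3+O\big(T^{\frac75+\ve}\big).
\]

We end with a heuristic explanation of the exponent. A shell of thickness $1/M$ consists of about $T^2/M$ patches of unit volume. Such a patch corresponds to $\ell^2=1/a$ in \S2. At the resolution of $\mathcal U$, it can meet an affine lattice in about $\ell^{12}/a=(M^2/T)^7$ different ways. The patches outnumber these configurations exactly when $M<T^{3/5}$. For thinner shells, even a perfect solution of the second spacing problem would not prevent all the patches from being atypical. An exponent below $\frac75$ therefore seems to require a different idea.

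\end{document}
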